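\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newtheorem{Proposition}{Proposition}
\newtheorem{Statement}{Statement}
\newtheorem{Lemma}{Lemma}
\def\CC{\mathbb C}
\def\RS{\mathfrak R}
\def\FF{\mathbf F}
\def\NN{\mathcal N}
\def\ddc{\operatorname{dd^c}}
\def\ord{\operatorname{ord}}
\def\dist{\operatorname{dist}}
\def\loc{{\rm loc}}

\begin{document}

\title{\bf Polynomial Hermite--Pad\'e $m$-system for elliptic functions and Painlev\'e transcendents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Hermite--Pad\'e $m$-system for transcendental meromorphic functions whose poles have a two-dimensional distribution. The class considered contains the tuples $[1,f,\dots,f^m]$, where $f$ is any nonconstant elliptic function or any solution of the first Painlev\'e equation. It also contains all tuples of elliptic functions that define a semistable vector bundle. After a scaling, we find the weak asymptotics of the polynomials, and the limit distribution of the poles, the exact domain of convergence and the rate of convergence of the simultaneous rational approximants. The role of the Nuttall partition is taken by a quadrature domain, which the poles fill. For elliptic functions this domain is a disc and the distribution is uniform. We also prove a functional analogue of Schmidt's subspace theorem for these tuples and for arbitrary tuples of elliptic functions. In particular, Kolchin's question on Roth's theorem has an affirmative answer for the first Painlev\'e transcendents.
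\end{abstract}

\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}\label{s1}

Let $f_0\equiv1,f_1,\dots,f_m$ be germs of holomorphic functions at the origin, and let $F=(f_0,\dots,f_m)$. Fix $k\in\{1,\dots,m\}$ and put
\[
l:=m+1-k.
\]
We regard a tuple of polynomials $P_{n;i_1,\dots,i_k}$, $0\le i_1<\dots<i_k\le m$, as one polynomial $P_n$ with values in $\bigwedge^k\CC^{m+1}$. In this notation, the \textit{$k$th polynomials of the Hermite--Pad\'e $m$-system} of order $n$, introduced by Komlov~\cite{Ko}, are defined by
\begin{equation}\label{hp}
P_n\not\equiv0,\qquad \deg P_n\le ln,\qquad \ord_0(F\wedge P_n)\ge(m+1)n+1.
\end{equation}
They exist for every $n$ and need not be unique. Our results remain true if the last two bounds are relaxed by $o(n)$.

For $k=1$ we obtain the Hermite--Pad\'e polynomials of type~II, $P_n=(q_{n,0},\dots,q_{n,m})$. For $k=m$ the remainder $F\wedge P_n$ is a linear form $\sum_jQ_{n,j}f_j$, which is the type~I problem. For $m=1$ the ratio $q_{n,1}/q_{n,0}$ is the diagonal Pad\'e approximant $[n/n]_{f_1}$.

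Suppose that the $f_j$ are meromorphic on an $(m+1)$-sheeted covering of the sphere. Then the asymptotics of $P_n$ is described by the Nuttall partition of the covering; see \cite{Nu84,KPSC} and, for general $k$ under a connectedness condition, \cite{Ko}. For $m=1$ and multivalued functions with a polar singular set the answer is Stahl's theorem~\cite{Sta}. In all these cases the zeros are attracted to a system of curves.

Much less is known for transcendental functions meromorphic in $\CC$. The Nuttall--Pommerenke theorem \cite{Nu70,Po} gives convergence of $[n/n]_f$ in capacity on each fixed compact set. It does not say where the poles go, or how large a part of the plane an approximant of given order reproduces. Answers are available for the exponential function \cite{SV,KVW} and for entire functions with smooth coefficients~\cite{Lu}. Pad\'e approximants are a standard tool for computing poles of Painlev\'e transcendents \cite{No,FW,VA}. However, we know of no limit theorem for the poles of these approximants, or of the approximants to the Weierstrass function. (The `elliptic-type' functions of \cite{BY} are two-valued and belong to Stahl's theory.)

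In the present paper we prove such theorems, for all $m$ and $k$. The zeros now fill a two-dimensional domain. This domain is obtained by sweeping a point mass at the origin onto the distribution of the poles of $F$.

The proofs in \cite{KPSC,Ko} rest on the fact that the remainder has a bounded number of free zeros. For transcendental functions, even the weaker assertion that its order at the origin exceeds the prescribed one by $o(n)$ is a Diophantine problem. Kolchin~\cite{Kol} proved an analogue of Liouville's theorem for solutions of algebraic differential equations and asked for an analogue of Roth's theorem. This was obtained for algebraic functions by Uchiyama~\cite{Uc}, and for solutions of linear equations by D.~and G.~Chudnovsky~\cite{CC} and Osgood~\cite{Os}. We obtain it, in the form with $m+1$ functions, for the nonlinear classes considered here.

We work with limits of normalized logarithms of holomorphic functions, as in the method of Eremenko and Sodin~\cite{ES}. The main step combines two facts. A polynomial vector that follows a negatively curved subbundle must have at least the corresponding density of zeros. On the other hand, the boundary of the region where it follows the subbundle acts only through a singular measure, which the poles of $F$ cannot compensate.

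The results are stated in \S\,\ref{s2} and applied to the reconstruction of a function and its poles in \S\,\ref{s3}. In \S\,\ref{s4} we introduce the bundles attached to the $m$-system. Theorems \ref{t1} and \ref{t2} are proved in \S\,\ref{s5}, and Theorem~\ref{t3} in \S\,\ref{s6}. In \S\,\ref{s7} we check the hypotheses for the examples named above and indicate what is left open.

\section{Statements of the main results}\label{s2}

From now on the $f_j$ are meromorphic in $\CC$ and holomorphic at the origin. Let $\FF=(\FF_0,\dots,\FF_m)$ be an entire vector function without zeros that is proportional to $F$. The zeros of $\FF_0$, counted with multiplicities, are called the \textit{poles of the tuple}. We write $\|\cdot\|$ for Euclidean norms, $dA$ for area, and $\ddc$ for $\frac1{2\pi}\Delta$, so that $\ddc\log|z|=\delta_0$. Convergence in measure refers to area on bounded sets.

We assume that one of the following conditions holds.

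\medskip
\textbf{(A)} $f_j=f^j$, and there are $\alpha\ge0$, $\beta>-1$ with the following properties. The functions
\[
t\mapsto|h|^{-\alpha}f(h+|h|^{-\beta}t),\qquad |h|\ge1,
\]
form a normal family in $\CC$, none of whose limits is identically $\infty$. The Nevanlinna characteristic satisfies $\liminf_{r\to\infty}T(r,f)/r^\rho>0$, where $\rho:=2\beta+2$.

\medskip
\textbf{(B)} The $f_j$ are elliptic functions with a common period lattice $\Gamma$ and are linearly independent over $\CC$. On the torus $\CC/\Gamma$, the quotient of the trivial bundle $\mathcal O^{m+1}$ by the line bundle spanned by $F$ is semistable. Here we put $\alpha=\beta=0$ and $\rho=2$.

\medskip
Condition (A) singles out the functions of maximal growth in Steinmetz's generalized Yosida classes \cite{St12,St17}. It holds for all nonconstant elliptic functions and all solutions of $w''=6w^2+z$. Condition (B) holds, for example, for $[1,\wp,\wp',\dots,\wp^{(m-1)}]$, expanded at a regular point. See \S\,\ref{s7}.

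Put $R_n:=n^{1/\rho}$ and $\zeta=z/R_n$. Let $\NN\subset\mathbb N$ be a sequence along which the scaled poles have a weak limit:
\begin{equation}\label{lam}
\frac1{mn}\sum_{\FF_0(p)=0}\delta_{p/R_n}\longrightarrow\lambda .
\end{equation}
We will see that every sequence of indices contains such a subsequence, and that $\lambda$ is absolutely continuous. For elliptic functions one can take $\NN=\mathbb N$.

Let $G$ be the smallest locally integrable function on $\CC$ such that
\begin{equation}\label{obs}
G\ge0,\qquad \ddc G\le\lambda-\delta_0,
\end{equation}
and put
\[
\Omega:=\{G>0\},\qquad V(\zeta):=G(\zeta)+\log|\zeta|.
\]
This is the obstacle problem of partial balayage, and $\Omega$ is the quadrature domain of $\delta_0$ with respect to $\lambda$; see~\cite{Sa}. The proof will show that $G$ exists, $V$ is continuous, $\Omega$ is an open set containing $0$, and
\[
\ddc V=\lambda|_\Omega,\qquad\lambda(\Omega)=1.
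\]

\begin{theorem}\label{t1}
Suppose that {\rm(A)} or {\rm(B)} holds. Let $P_n$ be any $k$th polynomials of the $m$-system, normalized by $\max_{|z|\le R_n}\|P_n(z)\|=1$. Then the following assertions hold as $n\to\infty$, $n\in\NN$.

$1)$ In $L^1_\loc(\CC)$,
\begin{gather}
\frac1n\log\|P_n(R_n\zeta)\|\to l\Bigl(V(\zeta)-\max_{|\xi|\le1}V(\xi)\Bigr),\label{as1}\\
\frac1n\log\frac{\|F\wedge P_n\|}{\|F\|\,\|P_n\|}(R_n\zeta)\to-(m+1)G(\zeta).\label{as2}
\end{gather}

$2)$ For almost every constant vector $(c_{i_1,\dots,i_k})$, the zero counting measures of the polynomials $\sum c_{i_1,\dots,i_k}P_{n;i_1,\dots,i_k}(R_n\zeta)$, divided by $n$, converge weakly to $l\lambda|_\Omega$.
\end{theorem}

\begin{theorem}\label{t2}
Suppose that {\rm(A)} or {\rm(B)} holds, and let $k=1$. Then the following assertions hold as $n\to\infty$, $n\in\NN$.

$1)$ For each $j$, the zero counting measures of $q_{n,j}(R_n\zeta)$, divided by $n$, converge weakly to $m\lambda|_\Omega$.

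$2)$ In $L^1_\loc(\CC)$,
\[
\frac1n\log\max_{1\le j\le m}\Bigl|\frac{q_{n,j}}{q_{n,0}}-f_j\Bigr|(R_n\zeta)\to-(m+1)G(\zeta).
\]

$3)$ If, along some subsequence, all the differences $(q_{n,j}/q_{n,0}-f_j)(R_n\zeta)$ tend to zero in measure on a Borel set $E$, then $\lambda(E\setminus\Omega)=0$.

$4)$ For every compact set $K\subset\Omega\setminus\{0\}$ and every $\varepsilon>0$ there is $\eta>0$ with the following property. For large $n$, all but at most $\varepsilon n$ poles of the tuple in $R_nK$ lie within $e^{-\eta n}$ of a zero of $q_{n,0}$.
\end{theorem}

The next result requires neither a subsequence nor semistability.

\begin{theorem}\label{t3}
Suppose that {\rm(A)} holds, or that $1,f_1,\dots,f_m$ are arbitrary linearly independent elliptic functions with a common period lattice. Then for every $\varepsilon>0$, all sufficiently large $n$, and all polynomials $Q_0,\dots,Q_m$ of degree at most $n$, not all zero,
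\[
\ord_0\sum_{j=0}^mQ_jf_j\le(m+1+\varepsilon)n.
\]
\end{theorem}

The constant $m+1$ cannot be decreased, in view of \eqref{hp}.

\section{Reconstruction of a meromorphic function and its poles from a germ}\label{s3}

Consider case (B). Let $d$ be the number of poles of the tuple in a period parallelogram, and let $|\Gamma|$ be the area of this parallelogram. Then $\lambda=\frac{d}{m|\Gamma|}dA$. Put $r_0:=(m|\Gamma|/(\pi d))^{1/2}$. Lemma~\ref{Lobs} below shows that
\[
G(\zeta)=\log\frac{r_0}{|\zeta|}-\frac12\Bigl(1-\frac{|\zeta|^2}{r_0^2}\Bigr)\quad\text{for }|\zeta|\le r_0,
\]
and $G=0$ elsewhere. Thus Theorem~\ref{t2} is a circular law.

\begin{Corollary}\label{c1}
Under condition {\rm(B)}, the zeros of each polynomial $q_{n,j}(\sqrt n\,\zeta)$ are asymptotically uniformly distributed in the disc $|\zeta|<r_0$. For $m=1$ and any nonconstant elliptic function $f$ holomorphic at the origin,
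\[
\bigl|[n/n]_f-f\bigr|^{1/n}(\sqrt n\,\zeta)\to\frac{|\zeta|^2}{r_0^2}\exp\Bigl(1-\frac{|\zeta|^2}{r_0^2}\Bigr)
\]
in measure in this disc. No subsequence of $([n/n]_f-f)(\sqrt n\,\zeta)$ tends to zero in measure on a set of positive area outside the disc.
\end{Corollary}

A rational function of degree $n$ has $n$ poles. The following result says that Pad\'e approximants use almost all of them to reproduce true poles.

\begin{Corollary}\label{c2}
Let $f$ be a nonconstant elliptic function or a solution of the first Painlev\'e equation, and let $f$ be holomorphic at the origin. For every $\varepsilon>0$ there is $\eta>0$ such that, for all large $n$:

$1)$ $\ord_0(qf-p)\le(2+\varepsilon)n$ for all polynomials $p$ and $q\not\equiv0$ of degree at most~$n$;

$2)$ at least $(1-\varepsilon)n$ poles of $f$, counted with multiplicities, lie within $e^{-\eta n}$ of poles of $[n/n]_f$.
\end{Corollary}

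\begin{proof}
Assertion 1) is Theorem~\ref{t3} for $m=1$.

Cancel the greatest common divisor of $q_{n,0}$ and $q_{n,1}$, and let $j$ be its degree. The new pair has degree at most $n-j$ and remainder of order at least $2n+1-j$. By 1), $j=o(n)$, so Theorem~\ref{t2} applies to the coprime pair.

If 2) were false, it would fail along a sequence of indices with $\eta=\eta_n\to0$. Pass to a subsequence satisfying \eqref{lam}, and choose a compact set $K\subset\Omega\setminus\{0\}$ whose interior has $\lambda$-measure greater than $1-\varepsilon/2$. Assertion 4) of Theorem~\ref{t2} gives a contradiction.
\end{proof}

In case (A), neither $R_n$ nor $\Omega$ depends on $m$, while the polynomials of order $n$ use about $(m+1)n$ Taylor coefficients. So for a given number of coefficients, the domain of reconstruction is largest for $m=1$. For algebraic functions, by contrast, the larger system gives access to further sheets~\cite{Ko}.

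\section{The vector bundles associated with the $m$-system}\label{s4}

We treat the two cases together. In case (A), let
\[
\RS=\widehat\CC,\qquad\Phi(w)=(1:w:\dots:w^m),\qquad\varphi_n(\zeta)=R_n^{-\alpha}f(R_n\zeta).
\]
In case (B), let $\RS=\CC/\Gamma$, let $\Phi\colon\RS\to\mathbb P^m$ be defined by $F$, and let $\varphi_n(\zeta)=R_n\zeta\bmod\Gamma$. Put $T_n:=\operatorname{diag}(R_n^{-j\alpha})_{j=0}^m$. In both cases $T_nF(R_n\zeta)$ represents the point $\Phi(\varphi_n(\zeta))$, and $\|T_n^{\pm1}\|=n^{O(1)}$.

Let $\mathcal L\subset\mathcal O^{m+1}$ be the line bundle on $\RS$ spanned by $\Phi$. Denote its degree by $-d$, and put $\mathcal Q:=\mathcal O^{m+1}/\mathcal L$. In case (A) we have $d=m$ and $\mathcal Q\cong\mathcal O(1)^m$. Indeed, $\mathcal Q^*$ consists of the binary forms of degree $m$ that vanish at a given point, and each of them is a linear form times a form of degree $m-1$. So $\mathcal Q$ is always semistable of slope $d/m$.

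Let $\omega$ be the spherical or flat area form on $\RS$ of total mass $d/m$, and put
\[
\lambda_n:=\frac1n\varphi_n^*\omega.
\]

\begin{Lemma}\label{Lmeas}
The measures $\lambda_n$ have uniformly bounded masses on each disc, and uniformly bounded densities on each compact subset of $\CC\setminus\{0\}$ for large $n$. Every weak limit $\lambda$ of these measures is absolutely continuous, has density $O(|\zeta|^{\rho-2})$, and has infinite total mass.
\end{Lemma}

\begin{proof}
In case (B), $\lambda_n=\frac d{m|\Gamma|}dA$. Consider case (A), and write $\omega_f:=f^*\omega$. By Marty's criterion, for each fixed $t>1$ the spherical derivative of $R^{-\alpha}f$ is $O(R^\beta)$ on $\{R/t\le|z|\le tR\}$. This bounds the densities of $\lambda_n$.

For a constant $b>0$ we have
\[
\omega_{bf}-\omega_f=\ddc\psi,\qquad\psi=\frac12\log\frac{1+b^2|f|^2}{1+|f|^2},\qquad|\psi|\le|\log b|.
\]
Hence, for a fixed test function $\chi$, the integrals of $\chi(z/R)$ against $\omega_{bf}$ and $\omega_f$ differ by $O(|\log b|)$. Taking $b=R^{-\alpha}$ gives $\omega_f\{R\le|z|\le2R\}=O(R^\rho)$, and so $\omega_f\{|z|\le R\}=O(R^\rho)$. The Ahlfors--Shimizu formula and the lower bound for $T(r,f)$ now give $\omega_f\{|z|\le R\}\asymp R^\rho$.

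By the same comparison, $\lambda_n$ has the same weak limits as the image of $\omega_f/n$ under $z\mapsto z/R_n$. This gives the bound on the masses and $\lambda\{|\zeta|\le t\}\asymp t^\rho$. Here $\omega_f$ can also be replaced by $\omega_{bf}$ with $b=(tR_n)^{-\alpha}$, which bounds the density of $\lambda$ by $Ct^{\rho-2}$ near $|\zeta|=t$.
\end{proof}

Until Statement~\ref{Spoles}, $\lambda$ denotes the weak limit of $\lambda_n$ along a subsequence. We will show there that it is the measure in \eqref{lam}.

The $k$th polynomials take values in the middle term of the exact sequence
\begin{equation}\label{seq}
0\to\mathcal S\to\textstyle\bigwedge^k\mathcal O^{m+1}\to\mathcal T\to0,\qquad
\mathcal S:=\mathcal L\otimes\bigwedge^{k-1}\mathcal Q,\quad\mathcal T:=\bigwedge^k\mathcal Q.
\end{equation}
The fibre of $\mathcal S$ is the kernel of exterior multiplication by $\Phi$. The distance from a vector $s$ to this fibre is $\|\Phi\wedge s\|/\|\Phi\|$.

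We normalize the curvature $\Theta$ of a Hermitian bundle so that the integral of its trace is the degree. A holomorphic section $s\not\equiv0$ then satisfies the Poincar\'e--Lelong inequality
\begin{equation}\label{PL}
\ddc\log|s|\ge\sum_{x}\ord_x(s)\,\delta_x-\frac{\langle\Theta s,s\rangle}{|s|^2}.
\end{equation}

We use the following form of the Narasimhan--Seshadri theorem; see \cite[Ch.~VI]{Kob}. Let a bundle on a compact Riemann surface be semistable of slope $\int\omega$. Then for every $\delta>0$ it has a Hermitian metric with $(1-\delta)\omega\le\Theta\le(1+\delta)\omega$. Apply this to $\mathcal Q$, and give $\mathcal L$ a metric of curvature $-m\omega$. We find that, for every $\delta>0$, there are metrics with
\begin{equation}\label{curv}
\Theta_{\mathcal S}\le(-l+\delta)\omega,\qquad\Theta_{\mathcal T}\le(k+\delta)\omega.
\end{equation}

\begin{Lemma}\label{Lcurv}
Let $s_n\colon\CC\to\bigwedge^k\CC^{m+1}$ be holomorphic, and let $\frac1n\log\|s_n\|$ converge in $L^1_\loc$ to a subharmonic function $v$. Suppose that
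\[
\dist\bigl(s_n(\zeta),\mathcal S_{\varphi_n(\zeta)}\bigr)/\|s_n(\zeta)\|\to0
\]
in measure on a Borel set $E$. Then $\ddc v\ge l\lambda|_E$.
\end{Lemma}

\begin{proof}
Fix a small $\delta>0$, metrics as in \eqref{curv}, and a smooth splitting of \eqref{seq}. Give the middle term the orthogonal sum of the metric of $\mathcal S$ and $t^{-2}$ times the metric of $\mathcal T$.

The second fundamental form of $\mathcal S$ is, up to sign, the adjoint of the off-diagonal part of $\bar\partial$ in this splitting. That part is a fixed form with values in $\operatorname{Hom}(\mathcal T,\mathcal S)$, so its norm is $O(t)$. By the formula for the curvature of a subbundle, the curvature $\Theta$ of the new metric satisfies
\[
\langle\Theta s,s\rangle\le(-l+\delta+O(t^2))\,|s|^2\omega\qquad\text{for }s\in\mathcal S.
\]
Fix $t$ small. By compactness there are $\epsilon,C>0$ such that $\Theta\le C\omega$ everywhere, and
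\[
\langle\Theta s,s\rangle\le(-l+2\delta)|s|^2\omega\qquad\text{if }\dist(s,\mathcal S)\le\epsilon\|s\|.
\]

Let $B_n$ be the set where $s_n$ satisfies the last condition. Applying \eqref{PL} to the pull-back under $\varphi_n$, we obtain
\[
\ddc\frac1n\log|s_n|\ge(l-2\delta)\lambda_n|_E-C\lambda_n|_{\CC\setminus E}-(l+C)\lambda_n|_{E\setminus B_n}.
\]
The norms $|\cdot|$ and $\|\cdot\|$ are equivalent, so the left-hand side tends to $\ddc v$. On compact subsets of $\CC\setminus\{0\}$ the densities of $\lambda_n$ are bounded. They therefore converge weak* in $L^\infty$, and the last term tends to zero. Thus
\[
\ddc v\ge(l-2\delta)\lambda|_E-C\lambda|_{\CC\setminus E}\qquad\text{on }\CC\setminus\{0\}.
\]
Restrict this inequality of measures to $E$, let $\delta\to0$, and use $\ddc v\ge0$ elsewhere.
\end{proof}

\section{Proofs of Theorems~\ref{t1} and \ref{t2}}\label{s5}

\subsection{Auxiliary results}

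We use three known facts.

(i) Let a sequence of subharmonic functions in a domain be locally bounded above. Then it either tends to $-\infty$ locally uniformly or has a subsequence converging in $L^1_\loc$ to a subharmonic function \cite[\S\,3.2]{Ho}.

(ii) (Hartogs' lemma.) If subharmonic functions $u_n$ converge in $L^1_\loc$ to a continuous function $u$, then $u_n\le u+o(1)$ uniformly on compact sets \cite[\S\,3.2]{Ho}.

(iii) If $u\in L^1_\loc$ and $\Delta u$ is a locally finite signed measure, then the absolutely continuous part of $\Delta u$ vanishes almost everywhere on $\{u=0\}$ \cite{APR}.

For a polynomial $P_n\not\equiv0$ with values in $\bigwedge^k\CC^{m+1}$, normalized as in Theorem~\ref{t1}, put
\[
v_n(\zeta):=\frac1n\log\|P_n(R_n\zeta)\|,\qquad
g_n(\zeta):=\frac1n\log\frac{\|F\|\,\|P_n\|}{\|F\wedge P_n\|}(R_n\zeta)\ge0.
\]

\begin{Statement}\label{Smain}
Suppose that $\lambda_n\to\lambda$ and that, for some $\kappa,\nu\ge0$,
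\[
\deg P_n\le\kappa n+o(n),\qquad\ord_0(F\wedge P_n)\ge\nu n-o(n).
\]
Then, along a subsequence, $v_n\to v$ and $g_n\to g$ in $L^1_\loc(\CC)$, where $v$ is subharmonic and $v\le\kappa\log^+|\zeta|$. Put $E:=\{g>0\}$ and $D:=\frac{m+1}{l}v-g$. Then
\begin{gather}
\ddc v\ge l\lambda|_E,\label{in1}\\
\ddc D\ge\nu\delta_0+\frac kl\bigl(\ddc v-l\lambda|_E\bigr).\label{in2}
\end{gather}
In particular, $D$ is subharmonic and $\nu\le\frac{m+1}l\kappa$.
\end{Statement}

\begin{proof}
We have $v_n\le(\kappa+o(1))\log^+|\zeta|$ and $\max_{|\zeta|\le1}v_n=0$. So (i) gives the limit $v$, and its Riesz mass is at most $\kappa$.

Put $s_n(\zeta):=(\bigwedge^kT_n)P_n(R_n\zeta)$, and let $\bar s_n$ be its image in $\varphi_n^*\mathcal T$. The matrices $T_n$ change norms by factors $n^{O(1)}$. Hence, uniformly in $\zeta$ and for any fixed metric on $\mathcal T$,
\begin{equation}\label{cmp}
\frac1n\log\|s_n\|=v_n+o(1),\qquad\frac1n\log|\bar s_n|=\mu_n+o(1),\quad\text{where }\mu_n:=v_n-g_n.
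\end{equation}
If $\bar s_n\not\equiv0$, then \eqref{PL} and \eqref{curv} give
\begin{equation}\label{rem}
\ddc\frac1n\log|\bar s_n|\ge(\nu-o(1))\delta_0-(k+\delta)\lambda_n.
\end{equation}

Fix a disc, and let $U_n(\zeta)=\int\log|\zeta-\xi|\,d\lambda_n(\xi)$, the integral being taken over this disc. The $U_n$ are bounded above in the disc and converge in $L^1$. For $\delta<1$, the functions $\frac1n\log|\bar s_n|+(k+1)U_n$ are subharmonic (or identically $-\infty$) and bounded above there. Apply (i) to an exhaustion of $\CC$ by discs. Along a subsequence, either $\mu_n\to-\infty$ in measure, or $\mu_n\to\mu$ in $L^1_\loc(\CC)$.

In the first case, Lemma~\ref{Lcurv} applies on the whole plane and gives $\ddc v\ge l\lambda$. This is impossible, since $\lambda$ has infinite mass. So the second case holds, and $g_n\to g:=v-\mu$. On $E$, the relative distance from $s_n$ to $\mathcal S$ equals $e^{-ng_n}n^{O(1)}$ and tends to zero in measure. Thus \eqref{in1} follows from Lemma~\ref{Lcurv}.

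The limit $\mu$ does not depend on the metric on $\mathcal T$. Passing to the limit in \eqref{rem} and letting $\delta\to0$, we find that
\[
\sigma:=\ddc\mu+k\lambda-\nu\delta_0\ge0.
\]
By (iii) applied to $g$, the absolutely continuous parts of $\ddc\mu$ and $\ddc v$ coincide almost everywhere on $\CC\setminus E$. The second of these is nonnegative. Since $\lambda$ is absolutely continuous, it follows that $\sigma\ge k\lambda|_{\CC\setminus E}$. Now $D=\frac klv+\mu$, and therefore
\[
\ddc D=\nu\delta_0+\frac kl\bigl(\ddc v-l\lambda|_E\bigr)+\bigl(\sigma-k\lambda|_{\CC\setminus E}\bigr).
\]
This proves \eqref{in2}. Finally, $D\le\frac{m+1}l\kappa\log^+|\zeta|$, so the Riesz mass of $D$ is at most $\frac{m+1}l\kappa$.
\end{proof}

\begin{Statement}\label{Spoles}
For each $j$, as $n\to\infty$,
\begin{equation}\label{nodef}
\frac1n\log\frac{|\FF_j|}{\|\FF\|}(R_n\zeta)\to0\quad\text{in }L^1_\loc(\CC).
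\end{equation}
The measures in \eqref{lam} differ from $\lambda_n$ by a sequence tending weakly to zero.
\end{Statement}

\begin{proof}
In case (B), the function $\log(|\FF_j|/\|\FF\|)$ is periodic and locally integrable, which gives \eqref{nodef}.

In case (A), it suffices to consider $m=1$ and a subsequence along which $\lambda_n$ converges. Apply Statement~\ref{Smain} with $k=1$ and $\kappa=\nu=0$ to the constant vectors $(1,0)$ and $(0,1)$. Then $v=0$, and $D=-g\le0$ is subharmonic in $\CC$, hence constant. If $g>0$, then \eqref{in1} gives $\lambda=0$, which is false. So $g=0$, and this is \eqref{nodef}.

The pull-back of the Fubini--Study form under $\Phi$ has the same total mass as $m\omega$. These two forms therefore differ by $\ddc$ of a smooth function on $\RS$. Consequently $\frac1n\ddc\log\|\FF(R_n\zeta)\|-m\lambda_n\to0$ weakly. It remains to use \eqref{nodef} with $j=0$.
\end{proof}

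Thus every sequence contains a subsequence satisfying \eqref{lam}, and $\lambda_n\to\lambda$ along $\NN$.

\begin{Lemma}\label{Lobs}
Let $V$ be continuous in $\CC$. Suppose that $G:=V-\log|\zeta|$ is nonnegative, is bounded near infinity, and vanishes at some point. If $\ddc V=\lambda|_{\{G>0\}}$, then $G$ is the smallest solution of \eqref{obs}.
\end{Lemma}

\begin{proof}
Clearly $G$ satisfies \eqref{obs}. Let $G'$ be another solution and put $V':=G'+\log|\zeta|$. Local potentials of $\lambda$ are continuous by Lemma~\ref{Lmeas}. So $V'$ has a lower semicontinuous representative, and $V'\ge\log|\zeta|$ everywhere.

The function $V-V'$ is upper semicontinuous, subharmonic in $\{G>0\}$, and nonpositive outside this set. It is also bounded above near infinity. Hence $(V-V')^+$ is a bounded subharmonic function in $\CC$, that is, a constant. This constant is zero, because $G$ vanishes somewhere.
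\end{proof}

\subsection{Proof of Theorem~\ref{t1}}

Apply Statement~\ref{Smain} with $\kappa=l$ and $\nu=m+1$ to an arbitrary subsequence of $\NN$. The Riesz mass of $D$ is at most $m+1$. So \eqref{in1} and \eqref{in2} force
\[
\ddc D=(m+1)\delta_0,\qquad\ddc v=l\lambda|_E.
\]
The function $D-(m+1)\log|\zeta|$ is harmonic in $\CC$ and bounded above, so it is constant. Hence
\[
V:=\frac g{m+1}+\log|\zeta|=\frac vl+{\rm const}.
\]
We have $\ddc V=\lambda|_E$, so $V$ is continuous by Lemma~\ref{Lmeas}. Also $\log|\zeta|\le V\le\log|\zeta|+C$ near infinity, whence $\lambda(E)=1$. Since $\lambda(\CC)=\infty$, the function $g$ vanishes somewhere.

By Lemma~\ref{Lobs}, $g/(m+1)$ is the function $G$ of \S\,\ref{s2}, and $E=\Omega$ up to a null set. The normalization of $P_n$ and (ii) give $\max_{|\zeta|\le1}v=0$. Thus the limits $v$ and $g$ do not depend on the subsequence, and \eqref{as1} and \eqref{as2} follow.

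Let $c$ be uniformly distributed on the unit sphere, and put
\[
u_n^c(\zeta):=\frac1n\log\frac{|\sum c_{i_1,\dots,i_k}P_{n;i_1,\dots,i_k}|}{\|P_n\|}(R_n\zeta).
\]
By unitary invariance, the mean of $|u_n^c(\zeta)|^2$ over $c$ equals $C/n^2$ whenever $P_n(R_n\zeta)\ne0$. These numbers are summable, so $u_n^c\to0$ in $L^2_\loc(\CC)$ for almost every $c$. Adding \eqref{as1} and applying $\ddc$, we obtain assertion 2). \qed

\subsection{Proof of Theorem~\ref{t2}}

Here $l=m$, and we write $q=P_n$ and $q_j=q_{n,j}$. The functions $v$, $g$ and $\mu$ are those found above. They are continuous in $\CC\setminus\{0\}$.

1) The sine of the angle between $q$ and $F$ at the point $R_n\zeta$ is $e^{-ng_n(\zeta)}$. By \eqref{as2} and \eqref{nodef}, $\frac1n\log|q_j(R_n\zeta)|\to v$ in measure on $\Omega$. Let $w$ be any $L^1_\loc$-limit of a subsequence of these functions. Then $w\le v$ in $\CC$, and $w=v$ in the open set $\Omega$.

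The Riesz measure of $w$ thus dominates $m\lambda|_\Omega$, and its total mass is at most $m$. So it equals $m\lambda|_\Omega$. Hence $v-w$ is harmonic in $\CC$ and vanishes in $\Omega$, so $w=v$. We have proved that
\begin{equation}\label{qj}
\frac1n\log|q_j(R_n\zeta)|\to v\quad\text{in }L^1_\loc(\CC),
\end{equation}
and 1) follows.

2) The vector $e:=q-q_0F$ satisfies $\|e\|\le\|F\wedge q\|\le\|F\|\,\|e\|$. By \eqref{nodef} with $j=0$, we have $\frac1n\log\|F(R_n\zeta)\|\to0$ in $L^1_\loc$. Now 2) follows from \eqref{as1}, \eqref{as2} and \eqref{qj}.

3) Since $\alpha\ge0$, we have $\|T_n\|\le1$, while $\|T_nF\|\ge1$. So the angle between $T_nq$ and $T_nF$ tends to zero in measure on $E$. Lemma~\ref{Lcurv} gives $m\lambda|_\Omega=\ddc v\ge m\lambda|_E$.

4) Put $2\gamma:=\min_Kg>0$. Near $K$ the densities of $\lambda_n$ are bounded, so their local potentials converge uniformly. By \eqref{cmp}, \eqref{rem} and (ii), we have $\mu_n\le\mu+o(1)$ on $K$.

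Let $p$ be a pole of the tuple with $\zeta_0:=p/R_n\in K$. Then $\FF_0(p)=0$, and hence $|q_0(p)|\le\dist(q(p),\CC\,\FF(p))=e^{n\mu_n(\zeta_0)}$. So for large $n$,
\[
\frac1n\log|q_0(p)|\le v(\zeta_0)-\gamma.
\]
Fix a small $t>0$. By \eqref{qj}, the mean of $\frac1n\log|q_0(R_n\zeta)|$ over the disc $|\zeta-\zeta_0|<t$ is at least $v(\zeta_0)-\gamma/2$ for large $n$, uniformly in $\zeta_0\in K$. Jensen's formula gives
\begin{equation}\label{jen}
\sum_\xi\log^+\frac t{|\xi-\zeta_0|}\ge\frac{\gamma n}2,
\end{equation}
where $\xi$ runs over the zeros of $q_0(R_n\zeta)$. There are at most $2mn$ such zeros.

Each disc of radius $n^{-1/2}=R_n^{-\beta-1}$ contains a bounded number of the points $\zeta_0$, counted with multiplicities. In case (B) this is clear. In case (A) it follows from normality and Hurwitz's theorem, since no limit function is identically $\infty$.

Call $p$ \textit{missed} if $q_0$ has no zero within $e^{-\eta n}$ of it. Fix $\xi$, and sum $\log^+(t/|\xi-\zeta_0|)$ over the missed poles. Those with $|\xi-\zeta_0|\le n^{-1/2}$ contribute at most $C(\eta n+\log R_n)$. The others contribute at most $Ct^2n$. Summing \eqref{jen} over the missed poles, we see that their number is at most
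\[
C'\gamma^{-1}(\eta+t^2+o(1))\,n,
\]
where $C'$ does not depend on $t$ or $\eta$. It remains to choose $t$ and $\eta$ small. \qed

\section{Proof of Theorem~\ref{t3}}\label{s6}

Suppose that the theorem fails. Then there are $\nu>m+1$ and, for infinitely many $n$, nonzero polynomial vectors $Q_n$ of degree at most $n$ such that
\[
\ord_0\langle F,Q_n\rangle\ge\nu n,\qquad\langle F,Q\rangle:=\sum_jf_jQ_j.
\]
In case (A) this contradicts Statement~\ref{Smain} with $k=m$ and $\kappa=1$.

Now let the $f_j$ be elliptic, with lattice $\Gamma=\mathbb Z\tau_1+\mathbb Z\tau_2$. We use exterior products of translates of $Q_n$. Casorati determinants play a similar part in the difference analogue of Cartan's theorem~\cite{HKT}.

Let $W\subset\CC^{m+1}$ be a subspace of dimension $s\ge1$, with Pl\"ucker vector $\Pi$. Put
\[
\theta(z,W):=\max_{x\in W,\ \|x\|=1}\frac{|\langle\FF(z),x\rangle|}{\|\FF(z)\|}
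=\frac{\|\iota_{\FF(z)}\Pi\|}{\|\FF(z)\|\,\|\Pi\|},
\]
where $\iota$ denotes contraction. This function is periodic in $z$ and Lipschitz in $W$. By a \textit{cell} we mean a parallelogram of the lattice. The area of a curve in the Grassmannian is normalized so that a rational curve has area equal to its Pl\"ucker degree.

\begin{Lemma}\label{Lcell}
For every $\delta>0$ there is $\epsilon>0$ with the following property. Let $W(z)$ be a holomorphic map from a cell to the Grassmannian. If $\theta(z,W(z))\le\epsilon$ on a part of the cell of relative area at least $\delta$, then the area of this map is at least $\epsilon$.
\end{Lemma}

\begin{proof}
Otherwise there is a sequence of such maps with $\epsilon\to0$ and with areas tending to zero. The area is a constant multiple of the Dirichlet integral. By the Poincar\'e inequality, a subsequence converges in $L^2$ to a constant $W_0$. Then $\theta(z,W_0)=0$ on a set of positive area. This contradicts the linear independence of the $f_j$.
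\end{proof}

\textit{Step 1: the exterior product.} Put $R_n=\sqrt n$, and normalize $Q_n$ by $\max_{|z|\le R_n}\|Q_n\|=1$. For periods $\gamma_1,\dots,\gamma_s\in\Gamma$, consider
\[
\Pi_n(z):=Q_n(z+\gamma_1)\wedge\dots\wedge Q_n(z+\gamma_s).
\]
Its degree is at most $sn$, and $\frac1n\log\|\Pi_n(R_n\zeta)\|\le s\log^+|\zeta|+o(1)$.

By (i) and a diagonal argument, we may assume the following for every finite tuple of periods: these functions either converge in $L^1_\loc$ or tend to $-\infty$ locally uniformly. The first alternative holds for $s=1$, $\gamma_1=0$, and the second holds whenever $s>m+1$. Fix a tuple with the largest $s$ for which the first alternative holds. Let $u$ be the limit, let $W_n(z)$ be the subspace defined by $\Pi_n(z)$, and put $\theta_n(z):=\theta(z,W_n(z))$.

\textit{Step 2: smallness near the origin.} The Laplacian of $\log\|\FF\|$ is periodic, so we can choose $\FF$ with $\|\FF(z)\|\asymp e^{a|z|^2}$ for some $a>0$. By Schwarz's lemma,
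\[
\frac{|\langle\FF,Q_n\rangle|}{\|\FF\|}(R_n\zeta)\le Ce^{an}|\zeta|^{\nu n},\qquad|\zeta|\le1.
\]
Since $F$ is periodic, expanding the contraction gives
\[
\frac{\|\iota_\FF\Pi_n\|}{\|\FF\|}(R_n\zeta)\le Ce^{an}(|\zeta|+o(1))^{\nu n},\qquad|\zeta|\le\frac12.
\]

The Riesz mass of $u$ is at most $s<\nu$. So the mean of $u$ over the circle $|\zeta|=t<1$ is at least $s\log t-C$. It follows that $u>a+\nu\log|\zeta|+2$ on a subset of $\{|\zeta|<1/2\}$ of positive area, say $3\delta$. For large $n$ we therefore have
\begin{equation}\label{small}
\theta_n(R_n\zeta)\le e^{-n}\quad\text{on a subset of }\{|\zeta|<1/2\}\text{ of area at least }2\delta.
\end{equation}

\textit{Step 3: approximate periodicity.} Let $K$ be a large parallelogram in the $\zeta$-plane, containing the unit disc, with sides parallel to $\tau_1$ and $\tau_2$. Let $\tau\in\{\tau_1,\tau_2\}$. By the maximality of $s$, there are numbers $M_n\to\infty$ such that
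\[
\|Q_n(z+\tau+\gamma_i)\wedge\Pi_n(z)\|\le e^{-M_nn},\qquad z\in R_nK,\quad i=1,\dots,s.
\]
So each factor of $\Pi_n(z+\tau)$ lies within $e^{-M_nn}/\|\Pi_n(z)\|$ of $W_n(z)$. All the factors have norm $e^{O(n)}$ at most. Hence
\begin{equation}\label{per}
\dist\bigl(W_n(z+\tau),W_n(z)\bigr)\le\frac{e^{(C_K-M_n)n}}{\|\Pi_n(z)\|\,\|\Pi_n(z+\tau)\|}.
\end{equation}

Since $u\not\equiv-\infty$, some coordinate of $\Pi_n(R_n\zeta)$ has modulus at least $e^{-Cn}$ at a point of the unit disc. Apply Cartan's minimum modulus estimate \cite[Lecture~11]{Le} to this coordinate. For every $\eta>0$, we obtain $\|\Pi_n(R_n\zeta)\|\ge e^{-C(K,\eta)n}$ on $K$, outside a union of discs whose radii have sum at most $\eta$.

Call $\zeta\in K$ \textit{good} if the lines through it in the directions $\tau_1$ and $\tau_2$ miss these discs. Choose $\eta$ so small that the remaining points of $K$ have area less than $\delta$, and relative area less than $\delta/8$.

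Let $\zeta,\zeta'$ be good, with $R_n(\zeta-\zeta')\in\Gamma$. They can be joined in $K$ by $O(\sqrt n)$ steps of the form $\pm\tau_i/R_n$ along two of these lines. By \eqref{per}, for large $n$,
\begin{equation}\label{chain}
|\theta_n(R_n\zeta)-\theta_n(R_n\zeta')|\le e^{-n}.
\end{equation}

\textit{Step 4: counting the cells.} The scaled cells that meet the disc $|\zeta|<1/2$ have total area less than $1$. By \eqref{small}, in one of them the good points with $\theta_n\le e^{-n}$ have relative area at least $\delta$. In at least half of the scaled cells contained in $K$, the points that are not good have relative area at most $\delta/2$. By \eqref{chain}, in each of these cells $\theta_n\le2e^{-n}$ on a part of relative area at least $\delta/2$.

By Lemma~\ref{Lcell}, each such cell contributes at least $\epsilon$ to the area of the rational curve $W_n$, where $\epsilon>0$ does not depend on $K$. The total area of this curve is at most $sn$. Hence
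\[
\frac{\epsilon}{2}\,(1-o(1))\,\frac{n\operatorname{area}K}{|\Gamma|}\le sn.
\]
This is false when $K$ is large enough. \qed

\section{Conditions (A) and (B)}\label{s7}

A nonconstant elliptic function $f$ satisfies (A) with $\alpha=\beta=0$. The tuple $[1,f,\dots,f^m]$ also satisfies (B), since its bundle $\mathcal Q$ is a direct sum of $m$ copies of one line bundle.

By Butler's theorem~\cite{Bu}, the bundle $\mathcal Q$ of a complete linear system of degree at least $2$ on an elliptic curve is semistable. This covers $[1,\wp,\wp',\dots,\wp^{(m-1)}]$, for which $d=m+1$.

Both conditions are invariant under translations of $z$. So any point at which the functions are holomorphic can serve as the origin.

\begin{Proposition}\label{PI}
Every solution of $w''=6w^2+z$ satisfies {\rm(A)} with $\alpha=1/2$ and $\beta=1/4$, so that $\rho=5/2$.
\end{Proposition}

\begin{proof}
Steinmetz \cite[\S\,3]{St17} proved that the functions $w_h(t):=h^{-1/2}w(h+h^{-1/4}t)$, $|h|\ge1$, form a normal family with no limit identically $\infty$. It remains to bound $T(r,w)$ from below. This bound belongs to the known growth theory of the equation (compare \cite{Sh,St17}), and we include a proof for completeness.

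As $h\to\infty$, the limits of $w_h$ satisfy $y''=6y^2+1$. All their poles, like those of $w$, are double. Hurwitz's theorem therefore gives $\delta,C>0$ such that, for large $|z|$, the discs $|z-p|\le\delta|p|^{-1/4}$ about the poles of $w$ are disjoint, and $|w(z)|\le C|z|^{1/2}$ outside them.

The function $H:=2w^3+zw-\frac12(w')^2$ satisfies $H'=w$. Let $h,h'$ lie in the annulus $R<|z|<2R$ outside these discs, with $|h-h'|<R$. Integrating along a segment with detours round the discs, we obtain
\begin{equation}\label{lip}
|H(h)-H(h')|\le C'R^{1/2}|h-h'|.
\end{equation}

Suppose that, along a sequence $R\to\infty$, the spherical area of the map $R^{-1/2}w$ over this annulus is $o(R^{5/2})$. Fix $\zeta$ with $1<|\zeta|<2$. By averaging, there are points $h=h_R$ such that $h/R\to\zeta$ and the spherical area over $|z-h|<R^{-1/4}$ tends to zero. Every limit of $w_h$ is then a constant $y$ with $6y^2=-1$. So $h$ eventually lies outside the discs, and
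\[
\frac{H(h)^2}{h^3}\to(2y^3+y)^2=-\frac2{27}.
\]

Pass to a subsequence along which $R^{-3/2}H(h_R)$ converges for a countable dense set of points $\zeta$. By \eqref{lip}, the limit extends to a continuous function $\Psi$ on $1<|\zeta|<2$ with $\Psi^2=-\frac2{27}\zeta^3$. No such function exists on an annulus about the origin.

Hence the spherical area in question is at least $cR^{5/2}$ for large $R$. It follows that
\[
T(4R,w)\ge T(4R,R^{-1/2}w)-O(\log R)\ge c'R^{5/2}.\qedhere
\]
\end{proof}

By \cite[\S\,3]{St17}, transcendental solutions of the second and fourth Painlev\'e equations satisfy the normality condition in (A), with $\alpha=\beta=1/2$ and $\alpha=\beta=1$ respectively. So Theorems \ref{t1}--\ref{t3} apply to those of them for which $T(r,w)\ge cr^3$ or $T(r,w)\ge cr^4$, respectively. The growth condition matters: the exponential function has bounded spherical derivative, but its characteristic is only of order $r$, and the scaled poles of its approximants approach a curve~\cite{SV}.

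Several questions are not settled here. For tuples of elliptic functions with an unstable bundle we prove Theorem~\ref{t3}, but we do not find the limit distribution. For $k\ge2$ the zero distribution is established for almost every linear combination of the polynomials, not for each of them. For Painlev\'e transcendents, $\Omega$ is expressed through the pole distribution $\lambda$, which we do not compute. Finally, Kolchin's problem for equations of arbitrary order remains open.

\begin{thebibliography}{99}\small

\bibitem{APR} L.~Ambrosio, A.~C.~Ponce, R.~Rodiac, Critical weak-$L^p$ differentiability of singular integrals, \textit{Rev. Mat. Iberoam.} \textbf{36} (2020), 2033--2072.

\bibitem{BY} L.~Baratchart, M.~Yattselev, Pad\'e approximants to certain elliptic-type functions, arXiv:1205.4480.

\bibitem{Bu} D.~C.~Butler, Normal generation of vector bundles over a curve, \textit{J. Differential Geom.} \textbf{39} (1994), 1--34.

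\bibitem{CC} D.~V.~Chudnovsky, G.~V.~Chudnovsky, Rational approximations to solutions of linear differential equations, \textit{Proc. Nat. Acad. Sci. USA} \textbf{80} (1983), 5158--5162.

\bibitem{ES} A.~Eremenko, M.~Sodin, The value distribution of meromorphic functions and meromorphic curves from the point of view of potential theory, \textit{St. Petersburg Math. J.} \textbf{3} (1992), 109--136.

\bibitem{FW} B.~Fornberg, J.~A.~C.~Weideman, A numerical methodology for the Painlev\'e equations, \textit{J. Comput. Phys.} \textbf{230} (2011), 5957--5973.

\bibitem{HKT} R.~Halburd, R.~Korhonen, K.~Tohge, Holomorphic curves with shift-invariant hyperplane preimages, \textit{Trans. Amer. Math. Soc.} \textbf{366} (2014), 4267--4298.

\bibitem{Ho} L.~H\"ormander, \textit{Notions of convexity}, Birkh\"auser, 1994.

\bibitem{Kob} S.~Kobayashi, \textit{Differential geometry of complex vector bundles}, Princeton Univ. Press, 1987.

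\bibitem{Kol} E.~R.~Kolchin, Rational approximation to solutions of algebraic differential equations, \textit{Proc. Amer. Math. Soc.} \textbf{10} (1959), 238--244.

\bibitem{Ko} A.~V.~Komlov, The polynomial Hermite--Pad\'e $m$-system for meromorphic functions on a compact Riemann surface, \textit{Sb. Math.} \textbf{212} (2021), 1694--1729.

\bibitem{KPSC} A.~V.~Komlov, R.~V.~Palvelev, S.~P.~Suetin, E.~M.~Chirka, Hermite--Pad\'e approximants for meromorphic functions on a compact Riemann surface, \textit{Russian Math. Surveys} \textbf{72} (2017), 671--706.

\bibitem{KVW} A.~B.~J.~Kuijlaars, W.~Van Assche, F.~Wielonsky, Quadratic Hermite--Pad\'e approximation to the exponential function: a Riemann--Hilbert approach, \textit{Constr. Approx.} \textbf{21} (2005), 351--412.

\bibitem{Le} B.~Ya.~Levin, \textit{Lectures on entire functions}, Amer. Math. Soc., 1996.

\bibitem{Lu} D.~S.~Lubinsky, Pad\'e tables of entire functions of very slow and smooth growth, \textit{Constr. Approx.} \textbf{1} (1985), 349--358.

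\bibitem{No} V.~Yu.~Novokshenov, Pad\'e approximations for Painlev\'e I and II transcendents, \textit{Theoret. and Math. Phys.} \textbf{159} (2009), 853--862.

\bibitem{Nu70} J.~Nuttall, The convergence of Pad\'e approximants of meromorphic functions, \textit{J. Math. Anal. Appl.} \textbf{31} (1970), 147--153.

\bibitem{Nu84} J.~Nuttall, Asymptotics of diagonal Hermite--Pad\'e polynomials, \textit{J. Approx. Theory} \textbf{42} (1984), 299--386.

\bibitem{Os} C.~F.~Osgood, Sometimes effective Thue--Siegel--Roth--Schmidt--Nevanlinna bounds, or better, \textit{J. Number Theory} \textbf{21} (1985), 347--389.

\bibitem{Po} Ch.~Pommerenke, Pad\'e approximants and convergence in capacity, \textit{J. Math. Anal. Appl.} \textbf{41} (1973), 775--780.

\bibitem{SV} E.~B.~Saff, R.~S.~Varga, On the zeros and poles of Pad\'e approximants to $e^z$. III, \textit{Numer. Math.} \textbf{30} (1978), 241--266.

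\bibitem{Sa} M.~Sakai, \textit{Quadrature domains}, Lecture Notes in Math. 934, Springer, 1982.

\bibitem{Sh} S.~Shimomura, Lower estimates for the growth of Painlev\'e transcendents, \textit{Funkcial. Ekvac.} \textbf{46} (2003), 287--295.

\bibitem{Sta} H.~Stahl, The convergence of Pad\'e approximants to functions with branch points, \textit{J. Approx. Theory} \textbf{91} (1997), 139--204.

\bibitem{St12} N.~Steinmetz, The Yosida class is universal, \textit{J. Anal. Math.} \textbf{117} (2012), 347--364; arXiv:1103.2073.

\bibitem{St17} N.~Steinmetz, A unified approach to the Painlev\'e transcendents, \textit{Ann. Acad. Sci. Fenn. Math.} \textbf{42} (2017), 17--49; arXiv:1601.04031.

\bibitem{Uc} S.~Uchiyama, Rational approximations to algebraic functions, \textit{J. Fac. Sci. Hokkaido Univ. Ser. I} \textbf{15} (1961), 173--192.

\bibitem{VA} W.~Van Assche, Approximating the poles of a Painlev\'e V transcendent for the Fredholm determinant of the sine kernel, arXiv:2610.38625.

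\end{thebibliography}

\end{document}
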